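\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\LL}{\mathbb L}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\DD}{\mathcal D}
\newcommand{\CC}{\mathcal C}
\newcommand{\PP}{\mathcal P}
\newcommand{\NN}{\mathcal N}
\newcommand{\St}{\mathcal S}
\newcommand{\e}{\mathbf e}
\newcommand{\ff}{\mathsf f}
\newcommand{\mm}{\mathsf m}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} \emph{#2.}}

\title[The Abrikosov lattice at positive temperature]{The Abrikosov lattice of vortex lines at positive temperature in three dimensions}
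\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the Abrikosov lattice survives thermal fluctuations in three dimensions. We work with the layered version of Nelson's model, in which vortex lines have a line tension and repel each other through the London potential, with an arbitrarily small hard core. When the lines are dilute and the temperature is small but fixed, their mean square distance to a single triangular lattice is at most of the order of the temperature, uniformly in the size of the sample. The Gibbs measure thus has Bragg peaks in the thermodynamic limit. The model is invariant under all horizontal translations and rotations, has no reference lattice, and allows dislocations, grain boundaries and entanglement. The proof erases defects scale by scale, and rests on a lower bound for the free energy of an anharmonic crystal with arbitrary dislocations.
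\end{abstract}
\maketitle

\section{Introduction}

Above its first critical field, a type-II superconductor is threaded by vortex lines, which are observed to form the triangular lattice named after Abrikosov. A mathematical explanation of this pattern has two parts: deriving an effective energy for the lines, and showing that its equilibrium states are crystals.

The first part was carried out in two dimensions by Sandier and Serfaty \cite{SS}. In three dimensions, Contreras and Jerrard \cite{CJ}, and then Rom\'an, Sandier and Serfaty \cite{RSS} for the full magnetic Ginzburg--Landau model near the first critical field, derived the energy of finitely many nearly parallel lines. Apart from a confinement, it consists of a quadratic line tension and of a repulsion between points at equal heights.

This paper is about the second part. At zero temperature the lines are straight and the question is planar; computer-assisted solutions for Coulomb interactions have recently been announced \cite{OAI,MS}. At positive temperature the third dimension is essential, since planar systems with reasonable short-range interactions cannot break translation invariance \cite{Ri}. Lines are expected to do so, and the physics of vortex matter is built on this expectation \cite{Bl}. We prove it for dilute lines, which is the regime close to the first critical field.

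\subsection{Description of the model}
We use the model of Nelson \cite{Ne,NS}, discretized in the direction of the field as in layered materials and in simulations \cite{NB}. Let $\omega=e^{i\pi/3}$, let $\Lambda=\Z+\omega\Z\subset\C$, and let
$$\T_L=(\C/L\Lambda)\times(\Z/L\Z),\qquad L\text{ a power of }2.$$
A \emph{configuration} consists of $L^2$ unlabeled points in each of the $L$ layers, called vortices, and of a bijection from each layer to the next, whose pairs are called \emph{links}. Its energy is
\begin{equation}\label{model}
H=\kappa\sum_{\text{links }(x,x')}|x-x'|^2+\sum_{\text{layers}}\ \sum_{\{x,x'\}}V(|x-x'|),\qquad
V(r)=\begin{cases}\dfrac{K_0(Mr)}{MK_1(M)}&r\ge a,\\ +\infty&r<a.\end{cases}
\end{equation}
Here $|x-x'|$ is the horizontal distance on the torus and $K_0,K_1$ are the modified Bessel functions. The parameter $M$ is the ratio of the lattice spacing to the penetration depth, $\kappa$ is the line tension, and $a$ is the size of the vortex core. The unit of energy is such that $V'(1)=-1$. The logarithmic repulsion of \cite{RSS} is the short-distance form of $K_0$.

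The Gibbs measure has density proportional to $e^{-\beta H}$ with respect to Lebesgue measure on positions and counting measure on bijections. Its expectation is denoted $\E_{\beta,L}$.

\subsection{Main theorem}
\begin{theorem}\label{main}
There exists $M_0$ such that for any $M\ge M_0$, $\kappa\ge1$ and $a\in(0,\frac12]$, there exist $\beta_0,C$ for which the following holds. For every $\beta\ge\beta_0$ and every power of two $L\ge\beta$,
\begin{equation}\label{eqmain}
\E_{\beta,L}\Big[\min_{c\in\C}\frac1{L^3}\sum_{x}\dist\big(x,(c+\Lambda)\times\Z\big)^2\Big]\le\frac C\beta .
\end{equation}
In particular, for every horizontal vector $K$ with $K\cdot\Lambda\subset2\pi\Z$,
\begin{equation}\label{bragg}
\liminf_{L\to\infty}\ \E_{\beta,L}\Big|\frac1{L^3}\sum_xe^{iK\cdot x}\Big|^2\ge1-\frac{C|K|^2}\beta .
\end{equation}
\end{theorem}

The point is that $\beta$ is fixed while $L\to\infty$. Defects of all sizes are then present, and \eqref{bragg} says that a continuous translation symmetry is nevertheless spontaneously broken.

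This is a case of the crystallization problem at positive temperature, surveyed in \cite{BL}. The closest results known to us are those of Giuliani and Theil \cite{GT}, who proved positional order in the three-dimensional Ariza--Ortiz model, and of Bauerschmidt, Conache, Heydenreich, Merkl and Rolles \cite{BCHMR}, on a related mesoscopic model. These models contain dislocations, but they are built on a given lattice and their elasticity is exactly quadratic. Nonconvex elasticity on a fixed lattice is treated in \cite{ABKM}, and orientational order with restricted or penalized defects in \cite{HMR,Au}. The Gibbs measure of nearly parallel filaments was studied in a mean-field scaling in \cite{LM}. To our knowledge, positional order at fixed temperature had not been proved for vortex lines with the London repulsion.

Let us also say what is not proved here. We take \eqref{model} as given, and do not derive its Gibbs measure from the Ginzburg--Landau functional. We do not treat a continuous height variable, high densities, or the melting transition.

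\subsection{Proof approach}
Without defects the energy can be made convex, and \eqref{eqmain} follows from the Brascamp--Lieb inequality. A dislocation loop of length $r$ costs an energy $\beta r$. Removing it, however, disturbs the thermal fluctuations in a volume $r^3$. A Peierls argument therefore requires free energies to a precision much better than surface order.

We proceed by induction on scales. At each scale, isolated small clusters of defects are replaced by a sample of perfect crystal. This changes the Hamiltonian by a tiny smooth term, so convexity is preserved. A defect that survives many scales either has many companions or is surrounded by strained regions, so its cost grows geometrically.

The main estimate, Proposition \ref{free}, compares the free energy of any dislocated crystal with that of the perfect one. Apart from a small fraction of the energy, the error is only a power of a logarithm per scale and per cluster. The fluctuations of wavelength $\ell$ contribute $\ell^{-3}$ per vortex, and they hardly feel defects much farther than $\ell$. What remains is a term linear in the strain. By symmetry it is a pressure, which does no work because the total area is fixed.

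Several ingredients are borrowed. The erasure is a form of Balaban's $\mathbf R$-operation \cite{Ba}, and the counting of defects follows Fr\"ohlich and Spencer \cite{FS}. The convexification by a null Lagrangian comes from \cite{FT,CDKM}, and the use of geometric rigidity at positive temperature from \cite{HMR}. Lemma \ref{local} is a weighted, static version of the coupling of Funaki and Spohn \cite{FuS}.

\subsection{Plan of the paper}
Section \ref{secprel} contains the deterministic preliminaries. Section \ref{secren} constructs the renormalized weights, assuming two propositions, and Section \ref{secconv} collects estimates on convex Hamiltonians. The free energy bound is proved in Section \ref{secfree}. The two propositions are proved in Sections \ref{secpei} and \ref{secact}, and the latter ends with the proof of Theorem \ref{main}.

\section{Preliminaries}\label{secprel}

\subsection{Notation}
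Constants $C_0,c_0$ are absolute, and $c_M$ denotes a constant bounded below by $M^{-C_0}$. We set $\eta=e^{-M/5}$ and take $M_0$ large, so that $C_0\eta\ll c_M$. Constants $C,c$ may depend on $M,\kappa,a$. Two parameters $c_1\in(0,1]$ and $\gamma\in(1,2]$ will be chosen in this order, and no constant depends on them. Finally $\beta$ is taken large, and $o(1)$ refers to $\beta\to\infty$, uniformly in $L$ and in the level.

We tile $\T_L$ by unit \emph{cells} (a rhombus in one layer) and by dyadic cells of side $r=1,2,4,\dots,L$. We write $N_r(F)$ for the number of cells of side $r$ meeting a set $F$. We let $\LL=\Lambda\times\Z$, and $P_r\subset\LL$ is the hexagonal prism of radius and half-height $r$. On a graph, $\nabla$ denotes differences along edges and $\|\cdot\|$ the $\ell^2$ norm.

\subsection{Energy splitting}
Let $V_0=V\mathbf 1_{r<3/2}$. The \emph{void} is the set of points at distance more than $1$ from all the vortices of their layer. For a vortex $x$, with horizontal link vectors $b^\pm$ and planar Voronoi cell $\mathcal V_x$, set
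$$h_x=\frac\kappa2\big(|b^+|^2+|b^-|^2\big)+\frac12\sum_{x'}V_0(|x-x'|)+\sqrt3\,|\mathcal V_x\cap B(x,1)|-3V(1)-\frac32 .$$
Since the total area is fixed, we have up to a constant
$$H=H_0+\sum_{\text{pairs}}V\mathbf 1_{r\ge3/2},\qquad H_0=\sum_xh_x+\sqrt3\,|\text{void}|.$$

Suppose that $x$ has exactly six \emph{neighbors}, that is, vortices of its layer at distance less than $3/2$. Its \emph{bonds} are $b_x=(b^0,\dots,b^5,b^+,b^-)\in\C^8$, where the $b^m$ point to the neighbors in counterclockwise order. We define
$$\e=(1,\omega,\dots,\omega^5,0,0),\qquad\alpha(b)=\frac16\sum_m\bar\omega^mb^m,\qquad s(b)=\dist(b,\mathbb S^1\e).$$
When $s(b_x)$ is small, $h_x=h(b_x)$ for a smooth function $h$.

Fix a convex function $\psi$, smooth on $(-\infty,1)$, equal to $0$ on $(-\infty,\frac12]$, to $1/(1-t)$ near $1^-$ and to $+\infty$ on $[1,\infty)$. With $\delta=M^{-9}$ and $\alpha=\alpha(b_x)$, let
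\begin{equation}\label{gx}
g_x=\exp\Big(-\psi\Big(\frac{|b_x-\alpha\e|}\delta\Big)-\psi\Big(\frac{|\alpha|-1}\delta\Big)-\psi\Big(\frac{1-|\alpha|}\delta\Big)\Big),
\end{equation}
and let $g_x=0$ if $x$ does not have six neighbors. The first two exponents are convex in $b_x$, and are called \emph{barriers}. The third is not convex, and is called the \emph{compression term}.

We declare each vortex \emph{good} with weight $g_x$ or \emph{bad} with weight $1-g_x$. The \emph{core} is the union of the bad vortices, of their links (as horizontal segments, in both layers) and of the void. We let $\mm$ be the number of bad vortices plus the number of unit cells meeting the core.

\begin{lemma}\label{ground}
We have $h\ge c_0s^2$ in a fixed neighborhood of $\mathbb S^1\e$. Moreover, whenever the weight is not zero,
\begin{equation}\label{split}
H_0\ge\sum_{x\text{ good}}h(b_x)+c_M\mm+\frac\kappa2\sum_{\text{links with two bad ends}}|x-x'|^2 .
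\end{equation}
\end{lemma}

\begin{proof}
We first disregard the links. Let the neighbors be at distances $1+t_m$, with angular gaps $\pi/3+\phi_m$. For $t=0$ the area of $\mathcal V_x$ is $\frac14\sum\tan(\pi/6+\phi_m/2)$. Hence
$$|\mathcal V_x|\ge\frac{\sqrt3}2+c_0|\phi|^2+\frac1{2\sqrt3}\sum t_m-C_0|t|(|t|+|\phi|).$$
Also $V(1+t)-V(1)+t\ge c_0\min(Mt^2,|t|)$. The linear terms cancel, and the first claim follows for $M$ large.

We now use Fejes T\'oth's hexagon theorem \cite[Chapter III]{FeT}. In a $1$-separated planar set, the part of a Voronoi cell within $1/\sqrt3$ of its center has area at least $\sqrt3/2$, and a cell of area $\sqrt3/2$ is a regular hexagon. In that case six points are at distance $1$ from the center and the others at distance at least $\sqrt3$.

Call $x$ crowded if it has a neighbor within $1-\epsilon_0$. By compactness, for a small absolute $\epsilon_0$, a vortex with no crowded vortex within distance $3$ either lies in the above neighborhood or has $|\mathcal V_x\cap B(x,1)|\ge\sqrt3/2+c_0$. In the second case $h_x\ge c_0$, since $V(1)\to0$ as $M\to\infty$. A crowded vortex is bad and has $h_x\ge e^{c_0M}$. This compensates the at most $C_0$ uncrowded vortices within distance $3$ of it, for which $h_x\ge-C_0$.

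After this redistribution, each bad vortex carries an energy at least $c_0\delta^2$, using half of its share of the link energy. A link $b$ meets at most $C_0(1+|b|^2)$ cells. A point of the void is either within $2$ of a bad vortex or the center of a unit disc of void. This gives \eqref{split}.
\end{proof}

\subsection{Convexification}
Let $D(b)=\frac1{3\sqrt3}\sum_m\operatorname{Im}(\overline{b^m}b^{m+1})$ be the normalized area of the six triangles around a vortex. Then $D(b)=|\alpha|^2+D(b-\alpha\e)$. The sum of $D(b_x)$ over good vortices does not depend on the position of a good vortex whose neighbors are good.

\begin{lemma}\label{convexify}
There are $\lambda>0$ and a smooth $f:\C^8\to\mathbb R$, with the symmetries of $h$, such that $f''\ge c_M$, $f-\lambda D=h$ where $s\le3\delta$, and $f-\lambda D\ge c_Ms^2$ wherever the two barriers are finite.
\end{lemma}

\begin{proof}
Only the six horizontal bonds need attention. By Lemma \ref{ground}, for a small absolute $\lambda$ the function $f_0=h+\lambda D$ has $f_0''\ge c_0$ on $\mathbb S^1\e$. Near this circle $|h''|\le C_0M$ and $|h'''|\le C_0M^2$. Let $\delta'=M^{-8}$. For $b,b'$ in the tube $\{s\le\delta'\}$ we claim that
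\begin{equation}\label{parab}
f_0(b')\ge f_0(b)+f_0'(b)(b'-b)+c_0|b'-b|^2 .
\end{equation}
If $|b-b'|\le M^{-3}$ this is Taylor's formula. Otherwise we project both points on the circle, where the remainder is exactly $\frac\lambda6|b-b'|^2$, and the error is $O(M^{-7})$.

Let $f_1$ be the supremum of the right-hand sides of \eqref{parab} and of $\lambda(1-\delta'/10)+\delta'^2|b'|^2$. Then $f_1''\ge c_M$, $f_1\ge f_0$ on the tube, and $f_1=f_0$ on $\{s\le20\delta\}$. Outside the tube, where the barriers are finite, $D\le1-\delta'/3$ and so $f_1-\lambda D\ge c_0\delta'$. We mollify $f_1$ at a very small scale, and glue the result to $f_0$ in $\{10\delta<s<15\delta\}$.
\end{proof}

\subsection{Charts and rigidity}\label{charts}
A \emph{chart} is an injective map from a set of good vortices to $\LL$ which preserves bonds, their cyclic order and the direction of links. In a chart, horizontal positions form a map $y$ from a subset of $\LL$ to $\C$. We write $\id$ for the horizontal coordinate on $\LL$.

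Away from the core, the bonds triangulate each layer by almost equilateral triangles, and links map neighbors to neighbors. So lattice coordinates can be continued along paths, consistently in simply connected regions. Within a layer they are locally $(1+C_0\delta)$-bi-Lipschitz. Lifting segments shows that if a ball misses the core, then the concentric ball of half the radius carries a $(1+C_0\delta)$-bi-Lipschitz chart. It is unique up to lattice translations and rotations.

Conversely, assign positions with all $g_x>0$ to a prism, a shell between two prisms, or the discrete torus with or without a prism removed. Assume that near each boundary component they agree with a configuration. The piecewise affine extension to a layer is an orientation-preserving local homeomorphism, hence is injective by a degree count. The positions thus form a true configuration with the prescribed bonds. We use this whenever we integrate over labeled positions.

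Finally we use the rigidity theorem of \cite{FJM}: on a Lipschitz domain, a gradient is $L^2$-close to one rotation, up to a scale-invariant constant times its $L^2$ distance to $SO(3)$. Applied to an interpolation of $(y,z)$, it gives, for $A$ a prism or a shell of fixed proportions,
\begin{equation}\label{fjm}
\min_{|R|=1}\sum_{x\in A}|b_x(y)-R\e|^2\le C_0\sum_{x\in A}s(b_x(y))^2 .
\end{equation}

\section{The renormalized weights}\label{secren}

\subsection{Scales and weights}
Let $n_j=\gamma^j$, and let $j_0$ be the largest integer with $n_{j_0}^{2000}\le\beta$. Set $L_j=1$ for $j<j_0$ and, for $j\ge j_0$,
$$L_{j_0}=n_{j_0}^2,\qquad L_{j+1}=j^{100}L_j,\qquad r_j=j^{50}L_j,\qquad T_j=e^{j^2},\qquad\delta_j=\frac{\delta}{10(j-j_0+1)^2}.$$
For $\beta$ large and $j\ge j_0$ we have
\begin{equation}\label{scales}
\sqrt j\le\log L_j\le j^{3/2},\qquad n_j^2\le L_j,\qquad L_{j+3}\le L_j^2,\qquad\beta\le L_j^{1001},\qquad j^C=o(n_j).
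\end{equation}
Let $Q_j$ be the average over translates of $P_{L_j}$, and the identity for $j<j_0$. Let $\alpha_j(x)=\alpha(b_x(Q_jy))$. If a chart centered at $x$ covers $P_{L_j}$, we set
$$g_{j,x}=\exp\big(-\psi(|\alpha_{j-1}(x)-\alpha_j(x)|/\delta_j)\big),$$
and otherwise $g_{j,x}=1$. This exponent is the \emph{barrier of level $j$}. These convex constraints serve to make the nonconvex one redundant:
\begin{equation}\label{redundant}
\begin{gathered}\text{if }g_{j,x}>0\text{ for }j_0\le j\le k\text{ and }|\alpha_k(x)|\ge1-\delta/4,\\ \text{then the compression term vanishes at }x.\end{gathered}
\end{equation}

A \emph{chain} of level $j$ is a set of at least $j$ points of $\T_L$, connected by hops of length at most $L_j/j$. A \emph{marked configuration of level $k$} is a configuration with its good and bad vortices, together with a set of \emph{twisted} vortices and a finite family of chains for each level $j\in[j_0,k]$. Its \emph{defect set} $\DD_j$ is the union of the core and of the twisted vortices and chains of levels at most $j$. A \emph{small cluster} of level $j$ is a component of $\DD_j$, for hops of length at most $1000r_j$, whose diameter is at most $5L_j$.

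Split $H-H_0=H_1+H_2$ with a smooth cutoff, $H_1$ containing distances below $L_{j_0}/2$ and $H_2$ distances above $L_{j_0}/4$. For $L\ge L_{k+1}$ we shall construct weights
\begin{equation}\label{rho}
\rho_k=e^{-\beta(H_0+H_1)}\prod_xg_x^\pm\ \prod_{j=j_0}^k\Big(\prod_xg^\pm_{j,x}\,e^{-U_{j,x}}\prod_{\text{chains }S}q_j(S)\Big)\prod_{j=j_0}^{k-1}\ \prod_{\text{small clusters }\CC}(1-\pi_\CC).
\end{equation}
Here $g^\pm$ means $1-g$ at bad, respectively twisted, vortices and $g$ elsewhere. Chains carry a measure $dS$, and families of $n$ chains the measure $dS^{\otimes n}/n!$. The numbers $\pi_\CC\in[0,1]$ are defined below. The following will hold.
\begin{enumerate}
\item[(a)] $U_{j_0,x}=0$. For $j>j_0$, $U_{j,x}$ vanishes at bad vortices, satisfies $|U_{j,x}|\le e^{-n_j/10}$, and depends only on the marked configuration of level $j-1$ within $4L_j$ of $x$. If this ball misses $\DD_{j-1}$, then $U_{j,x}=U_j(y|_{P_{L_j}})$, for a function $U_j$ on $\C^{P_{L_j}}$ with $\|U_j\|_{C^2}\le e^{-n_j/10}$.
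\item[(b)] $q_j(S)$ depends only on the configuration and the marks of lower level within $L_j$ of $S$. Moreover $0\le q_j\le\bar q_j$, where $\bar q_j$ depends only on $S$, and the integral of $\bar q_j(S)e^{10|S|n_j/j}$ over the chains meeting a given unit cell is at most $e^{-n_j}$.
\item[(c)] The local rules defining the factors do not depend on $L$, and commute with the isometries of $\C\times\Z$.
\end{enumerate}

Away from defects, $\rho_k$ is the product of the compression factors and of $\exp(-\HH+\lambda\beta\sum D(b_x))$, where $\HH=\sum_X\Phi_X(y)$. Each \emph{term} $X$ has a root $x$, and depends on the differences of $y$ in a prism of radius $\ell_X$ around $x$. The terms rooted at $x$ are:
\begin{itemize}
\item at level $j_0-1$, the \emph{elastic term} $\beta f(b_x)$, the two barriers in \eqref{gx}, and the halves of the pair terms of $\beta H_1$ between $x$ and $x+v$, for $v\in\Lambda$, $|v|\ge\sqrt3$;
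\item at level $j\in[j_0,k]$, the barrier of level $j$ and $U_j$.
\end{itemize}
We cut off each pair term smoothly outside $|y(x+v)-y(x)|\in[0.9|v|,1.1|v|]$, which does not affect true configurations. Pair terms and the $U_j$ are called \emph{weak}. Since $0.9|v|-1\ge0.3|v|$, their norms as functions of the bonds satisfy
\begin{equation}\label{weak}
\sum_{X\text{ weak, rooted at }x}\ell_X^{100}\|\Phi_X\|_{C^2}\le\eta\beta,\qquad\text{and hence}\qquad\HH''[w,w]\ge c_M\beta\|\nabla w\|^2 .
\end{equation}

\subsection{The first weight}
Chains come from the following identity. If $|u|\le\bar u$ and $\bar u$ does not depend on the configuration, then
\begin{equation}\label{poisson}
\exp\int u(S)\,dS=e^{-\int\bar u}\sum_{n\ge0}\frac1{n!}\int\prod_{i=1}^n(u+\bar u)(S_i)\,dS_i .
\end{equation}
The prefactor is a constant, and $q=u+\bar u$ lies between $0$ and $\bar q=2\bar u$.

To each pair of vortices attach two points $p,p'$, uniformly distributed in discs of radius $1/10$ around them. Let $S$ consist of $\lceil10j_0|p-p'|/L_{j_0}\rceil+1$ equally spaced points from $p$ to $p'$. Then $-\beta H_2=\int u\,dp\,dp'$, and the hard core gives $|u|\le C\beta e^{-|p-p'|}\mathbf 1_{|p-p'|\ge L_{j_0}/5}$. So (b) holds. This defines $\rho_{j_0}$, whose marginal on configurations is proportional to the Gibbs measure.

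\subsection{Erasing small clusters}
Assume that $\rho_k$ has been constructed, and write $r=r_k$. Let $\CC$ be a small cluster of level $k$. A \emph{center} of $\CC$ is a vortex whose distance to $\CC$ lies in $[10L_k,20L_k]$.

The points at distance between $8L_k$ and $500r$ from a point of $\CC$ form a simply connected region without defects. It thus has lattice coordinates, which we normalize to vanish at a center $x$. They are bi-Lipschitz within distance $200r$ on the layers that miss the inner ball. Comparing with such a layer, they are bi-Lipschitz on all layers up to an additive error $C_0L_k\ll r$. By Section \ref{charts} they give a chart onto $P_{22r}\setminus P_{r/2}$, the \emph{shell} of $x$. No line crosses the lateral part of the shell, so each layer has the same number of vortices inside the shell as a perfect crystal.

We say that the shell is \emph{bent} if
\begin{equation}\label{bent}
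\min_{|R|=1}\ \beta\sum_{P_{10r}\setminus P_r}|b(Q_ky)-R\e|^2>c_1n_k .
\end{equation}
A vortex of the shell is \emph{tight} if a barrier or compression term rooted there, of level at most $k$, exceeds $\beta L_k$. The center is \emph{admissible} if its shell is not bent and $P_{10r}\setminus P_r$ has no tight vortex.

Let $y^\partial$ be the restriction of $y$ to $P_{21r}\setminus P_{20r}$. Let $e^{-\mathcal W}$ be the product of the factors of the defect-free weight which involve $P_{20r}$, and let $Z(y^\partial)=\int e^{-\mathcal W}dy|_{P_{20r}}$.

The \emph{erasure} acts independently on each small cluster of level $k$. It picks a center uniformly. If the center is admissible then, with probability $Z/(Z+e^{-T_k})$, it replaces everything inside $P_{20r}$ by an unmarked perfect crystal of law $e^{-\mathcal W}/Z$. We let $\pi_\CC$ be the total probability of replacement.

Given $y^\partial$, a \emph{filling} is a marked configuration inside $P_{20r}$ whose defect set is one cluster $\CC$ of diameter at most $5L_k$, with an admissible center at the origin. Its weight is the product of the factors of $\rho_k$ that involve it, divided by the number of centers. The \emph{activity} is the measure
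\begin{equation}\label{zeta}
\zeta(y^\partial;d\CC)=\frac{\text{weight of the fillings with cluster in }d\CC}{Z(y^\partial)+e^{-T_k}} .
\end{equation}

Call a configuration \emph{standard} if it has no bad vortex and is of the form $y=\id+u$, with $u:\LL/L\LL\to\C$ and with the bonds of the lattice. Let $Z_k$ be the total mass of $\rho_k$, and $Z_k^\circ$ that of the unmarked standard configurations.

\begin{proposition}\label{peierls}
Assume that $\rho_k$ has been constructed, and that $L_{k+1}\le L\le L_{k+2}$. Then $Z_k-Z_k^\circ\le e^{-n_k}Z_k^\circ$.
\end{proposition}

\begin{proposition}\label{activity}
Assume that Proposition \ref{peierls} holds at level $k$.
\begin{enumerate}
\item The activity extends to all $y^\partial$, compatibly with the symmetries, as a $C^2$ function with values in measures and of $C^2$ norm at most $e^{-n_k/2}$.
\item If a center is admissible and $P_{21r}\setminus P_r$ has no tight vortex, then $Z(y^\partial)\ge e^{-T_k/2}$.
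\end{enumerate}
\end{proposition}

The proof of Proposition \ref{peierls} at level $k$ uses Proposition \ref{activity} only at levels below $k$.

\subsection{The induction step}
We now construct $\rho_{k+1}$. No factor of $\rho_k$ involves two erased prisms, and the remaining clusters are unaffected by the erasure. Summing over preimages, the image of $\rho_k$ is therefore $\rho_k\,\Xi\prod_\CC(1-\pi_\CC)$, where
\begin{equation}\label{gas}
\Xi=\sum_{m\ge0}\frac1{m!}\sum_{x_1,\dots,x_m}\int\prod_{i<i'}\mathbf 1_{\dist(\CC_i,\CC_{i'})>1000r}\ \prod_i\mathbf 1_{\dist(\CC_i,\DD_k)>1000r}\,\zeta_{x_i}(d\CC_i).
\end{equation}
Here $x_i$ ranges over the centers of charts covering $P_{22r}$, and $\zeta_{x_i}$ is the activity in that chart.

This is a hard-core gas, in which the clusters incompatible with a given one have total activity at most $Cr^3e^{-n_k/2}$. The Mayer expansion of $\log\Xi$ converges \cite{PU}. It has the form \eqref{gas} with $m\ge1$, the first product being replaced by the Ursell function. The latter is bounded by the number of spanning trees of the incompatibility graph, whose edges satisfy $\dist(x_i,x_{i'})\le1500r$.

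Let $-U_{k+1,x}$ be the sum of the terms with $m\le k$ and $x_1=x$. Away from $\DD_k$, it depends on $y$ only through the measures $\zeta_{x_i}$, with $x_i\in P_{L_{k+1}/2}$. So (a) follows from Proposition \ref{activity} and \eqref{scales}.

In the terms with $m>k$, we spread each $x_i$ over a disc of radius $1/10$. This gives a chain $S$ of $m$ points and a density $u(S)$. It is bounded by $(Ce^{-n_k/2})^m/m!$ times the number of trees on $S$ with edges shorter than $2000r$. We apply \eqref{poisson}. By Cayley's formula, the integral in (b) is at most
$$\sum_{m>k}\big(L_{k+1}^Ce^{-n_k/2+20n_k/k}\big)^m\le e^{-n_{k+1}}.$$
Finally we declare each vortex twisted at level $k+1$ with probability $1-g_{k+1,x}$. This defines $\rho_{k+1}$, and (c) is clear.

\section{Preliminaries on convex Hamiltonians}\label{secconv}

We recall some classical facts \cite{BrL,Ca,Vi}. Let $\mu\propto e^{-\GG}$, where $\GG''\ge A>0$ for a constant matrix $A$. Then $\operatorname{Cov}_\mu\le A^{-1}$. Moreover $\mu$ is the image of the Gaussian of covariance $A^{-1}$ by a contraction for the $A$-norm. It thus satisfies Gaussian concentration and the Poincar\'e inequalities
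\begin{equation}\label{poincare}
\|O-\E O\|_{L^p}\le C_p\big\|\,|A^{-1/2}O'|\,\big\|_{L^p},\qquad p\ge2.
\end{equation}
Marginals of log-concave densities are log-concave. Affine functions have equivalent $L^p$ norms, and in fixed dimension the mode lies within a bounded number of standard deviations of the mean.

\subsection{The perfect crystal}
Let $L_{k+1}\le L\le L_{k+2}$. Let $\mu^\circ$ be the Gibbs measure of $\HH(\id+u)$ on periodic $u$ with $u(0)=0$. By translation invariance $\E u=0$. By \eqref{weak} and the boundedness of the Green function in dimension three,
\begin{equation}\label{perfect}
\E|u(x)|^2\le C/\beta .
\end{equation}
Each $\alpha_k(x)-1$ is subgaussian with variance at most $C/(\beta L_k^3)$. By \eqref{redundant}, all compression terms vanish with probability at least $1-e^{-L_k}$. Each standard configuration has $L^2$ labelings, so
\begin{equation}\label{zcirc}
Z_k^\circ=\frac{\sqrt3}2\,(1+o(1))\int_{u(0)=0}e^{-\HH(\id+u)+\lambda\beta L^3}du .
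\end{equation}

\subsection{Barriers}
Each barrier $B$ is a convex function of an affine image $\xi$ of the field, of bounded dimension. We normalize $\xi$ to vanish at the unstrained crystal, with $B=0$ for $|\xi|\le1$ and $B=\infty$ for $|\xi|\ge C$.

\begin{lemma}\label{barrier}
Assume that $(\GG-B)''\ge A$, that $|\E\xi|\le1/4$, and that $\xi$ has variance at most $v\le c$ under the Gaussian of covariance $A^{-1}$. Then $\E[e^B\mathbf 1_{B>0}]\le e^{-c/v}$.
\end{lemma}

\begin{proof}
The density of $\xi$ is $e^{-B}p$, with $p$ log-concave. Its mode $\xi_0$ is within $C\sqrt v$ of $\E\xi$. There $B=0$, so $\xi_0$ is also a maximum of $p$. A homothety of small fixed ratio about $\xi_0$ increases $p$. It maps $\{1\le|\xi|\le C\}$ into the unit ball, at distance at least $c$ from $\E\xi$. We conclude by Gaussian concentration.
\end{proof}

Since $|\psi'|\le C_0(1+\psi)^2$ and $|\psi''|\le C_0(1+\psi)^3$, all moments of $B$, $B'$ and $B''$ are then $O(e^{-c/v})$. Under \eqref{weak}, a barrier of level $j$ has $v\le C/(\beta L_{j-1})$.

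\subsection{Locality}
The \emph{pin} of level $j$ at $x$ is
$$\PP_{j,x}(u)=\beta L_j^{-2}|Q_ju(x)|^2 .$$
Pins screen the influence of distant regions. In the next lemma only one of the two measures is required to stay away from the barriers.

Let $j\ge j_0$, $\ell=L_j$ and $\Omega\subset\LL$. Let $\tau\ge j$ be such that $|\Omega|,\beta,\ell\le e^\tau$. Consider two strongly convex Hamiltonians $\GG_1,\GG_2$, for fields $u_1,u_2$ whose index sets contain the $4\ell$-neighborhood of $\Omega$. We say that they \emph{agree in $\Omega$} if their parts involving $\Omega$ are the same, and consist of:
\begin{itemize}
\item terms $\Phi_X(\id+t_X\bar R_Xu)$ of level at most $j$, with $t_X\in[0,1]$ and $|R_X|=1$;
\item at each site, a convex combination of pins of levels at most $j$;
\item possibly, barriers $\psi(|Q_ju(x)|/c\ell)$ and linear terms.
\end{itemize}
We require all elastic terms to be present with $t_X=1$, unless all pins equal $\beta|u(x)|^2$. The linear terms are allowed to differ if $\E u_1=\E u_2$ in $\Omega$.

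\begin{lemma}\label{local}
Let $\GG_1,\GG_2$ agree in $\Omega$. Assume, for the sites and terms involved, that the fields and the gradients of the terms have $L^4$ norms at most $e^\tau$ under both measures. Assume also that, outside an event of probability $e^{-\tau^2}$, both fields satisfy $|u|\le\ell\tau^2$ and $|\nabla u|\le\tau^2$, and the barriers of $u_2$ are at most $\tau^3$. Let $\Omega_0$ be the set of sites at distance at least $\ell\tau^{20}$ from $\Omega^c$. Then the laws of $u_1|_{\Omega_0}$ and $u_2|_{\Omega_0}$ differ by at most $e^{-\tau^2/20}$ in total variation.
\end{lemma}

\begin{proof}
Adding independent Gaussian variables, we may assume that the two fields have the same dimension. Couple them by the Brenier map $u_2=T(u_1)$, and let $w=u_1-u_2$. The distributional Jacobians of $T$ and $T^{-1}$ dominate their absolutely continuous parts, which are positive symmetric matrices, inverse to each other \cite{Vi}. Integrating by parts in any real coordinate $i$ of $\Omega$ gives
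\begin{equation}\label{monotone}
\E\big[(\partial_i\GG_1(u_1)-\partial_i\GG_2(u_2))\,w_i\big]\le\E\big[2I-DT-(DT)^{-1}\big]_{ii}\le0 .
\end{equation}
We sum over $\Omega$ with the weight $\varphi=\exp(-\dist(\cdot,\Omega_0)/\ell\tau^{16})$. Linear terms drop out. The exceptional event and the terms near $\partial\Omega$ contribute at most $e^{C\tau-\tau^2/2}$.

On the support of a term $\Phi$ rooted at $x$, write $\varphi w=\varphi(x)(w+q)$. Then
$$|\nabla q|+|q|/\ell\le C\tau^{-16}(|\nabla w|+|w|/\ell)\le C\tau^{-14}.$$
The contribution of this term is $\varphi(x)$ times
\begin{equation}\label{onesided}
\big(\Phi'(u_1)-\Phi'(u_2-q)\big)(w+q)+\big(\Phi'(u_2-q)-\Phi'(u_2)\big)(w+q).
\end{equation}
Let $Y=\sum\varphi(|\nabla w|^2+|w|^2/\ell^2)$. For a barrier, the first part of \eqref{onesided} is nonnegative by convexity. Between $u_2$ and $u_2-q$ the barrier stays below $2\tau^3$, so $\psi''\le C\tau^9$ there. As $\delta_i^{-2}\le C\tau^4$ and there are at most $\tau$ levels, the second parts add up to at most $C\tau^{-2}Y$.

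The elastic and weak terms together give at least $c\beta\sum\varphi|\nabla w|^2-C\beta\tau^{-16}Y$, by \eqref{weak}. If the pins are $\beta|u(x)|^2$, they provide this bound in place of the elastic terms. For a pin of level $i$ we have $|q|\le CL_i|w|/\ell\tau^{16}$. So the pins give at least their weighted sum evaluated at $w$, minus $C\beta\tau^{-16}Y$.

By Poincar\'e's inequality, gradients and pins together control $\beta Y$. Hence $\E Y\le e^{C\tau-\tau^2/2}$, and the two laws on $\Omega_0$ are within $e^{-\tau^2/5}$ in Wasserstein distance. Their densities have gradients bounded by $e^{C\tau}$ in $L^1$; the linear terms are controlled because $\E\,\partial_i\GG=0$. Mollifying at scale $e^{-\tau^2/10}$ gives the result.
\end{proof}

\subsection{Centered measures}
For a strongly convex $\GG$ which is finite near $0$, let
$$\FF[\GG]=\min\Big\{\int\GG\,\nu+\int\nu\log\nu:\ \nu\text{ a probability density with }\int w\,\nu=0\Big\}.$$
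The minimizer is the \emph{centered measure} of $\GG$. It is proportional to $e^{-\GG}$ times the exponential of a linear form.

Along a path $\GG_t$ we have $\frac d{dt}\FF[\GG_t]=\E\dot\GG$. Let $\Pi$ be the projection of $L^2(\nu)$ onto the orthogonal complement of the affine functions. Differentiating the constraints gives
$$\dot\nu/\nu=-\Pi\dot\GG,\qquad\ddot\nu/\nu=\Pi\big((\Pi\dot\GG)^2-\ddot\GG\big).$$
Since $\Pi$ is bounded on $L^4$,
\begin{equation}\label{calculus}
\|\dot\nu/\nu\|_{L^2}\le\|\dot\GG-\E\dot\GG\|_{L^2},\qquad\|\ddot\nu/\nu\|_{L^2}\le C_0\|\dot\GG-\E\dot\GG\|^2_{L^4}+\|\ddot\GG\|_{L^2}.
\end{equation}

\section{Lower bound for the free energy of a dislocated crystal}\label{secfree}

Let $L_{k+1}\le L\le L_{k+2}$. Fix a configuration, with its good and bad vortices. Let $F$ be a union of unit cells which contains the $10^6$-neighborhood of the core and at least one vortex. The vortices in $F$ are \emph{frozen} and the others are \emph{free}. We keep the bonds fixed and let the free positions vary. Let $\ff=N_1(F)+\mm$ and
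$$\mathcal E(F)=\sum_{r=1,2,4,\dots,L}N_r(F)\log^{C}(\beta r),$$
with a sufficiently large exponent $C$.

In the fixed configuration, let $d(x)=\min(1+\dist(x,F),L/10)$. Let $J(x)$ be the largest $j\ge j_0$ with $L_{j+3}\le d(x)$, or $j_0-1$ if there is none. Let $\HH_F$ be the sum, over good roots $x$, of:
\begin{itemize}
\item the elastic term, and those barriers of \eqref{gx} which involve a free vortex;
\item the pair terms with $|v|\le d(x)/10$;
\item the terms of levels $j_0,\dots,J(x)$.
\end{itemize}
It satisfies \eqref{weak}. Let $\bar y$ be the mean of its Gibbs measure, with bonds $\bar b_x$, and let $\St=\sum_{\text{good}}s(\bar b_x)^2$.

\begin{proposition}\label{free}
We have
$$\int\exp\Big(-\HH_F+\lambda\beta\sum_{\text{good}}D(b_x)\Big)dy\le Z_k^\circ\exp\big(-c_M\beta\St+C_0\eta\beta\ff+\mathcal E(F)\big).$$
\end{proposition}

\begin{proof}
We write $\Err$ for any quantity bounded by $C_0\eta\beta(\St+\ff)+\mathcal E(F)$. Let $d_0=L_{j_0}^8$. The sum $\sum d^{-3}\log^Cd$ is $\Err$. So is $C\sqrt\beta$ times the number of good vortices with $d<d_0$, because this number is at most $\beta^{1/10}\ff$.

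\step1{Local orientations}
For $d(x)\ge10^3$, work in a chart around $x$ and let
$$\bar s(x)^2=d(x)^{-3}\sum_{x+P_{d(x)/10}}s(\bar b)^2,\qquad\tilde\alpha(x)=\sum_{x'}d(x')^{-3}\,\phi\Big(\frac{100(x-x')}{d(x')}\Big)\alpha(\bar b_{x'}),$$
where $\phi$ is a smooth radial bump supported in the unit ball. Let $R_x=\tilde\alpha/|\tilde\alpha|$. If this is undefined, or if $d(x)<10^3$, let $R_x$ be arbitrary. It is understood that $R_x$ rotates with the chart.

By \eqref{fjm}, on $x+P_{d/20}$ the function $\tilde\alpha$ is a fixed rotation of a positive function of order one, smooth at scale $d$, plus an error whose $m$-th derivatives are $O(\bar sd^{-m})$. On this prism we can therefore write $R_{x+v}=R_xe^{i\theta(v)}$, with $\theta(0)=0$ and
\begin{equation}\label{theta}
|\theta|\le C_0\bar s(x),\qquad\text{and}\qquad|\nabla^m\theta|\le C_0\bar s(x)d^{-m}\quad\text{if }\bar s(x)\le c_0,\ m=1,2.
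\end{equation}

Let $\epsilon_x=\bar R_x\bar b_x-\e$, and for a term $X$ rooted at $x$ let $u_X=\bar R_x\bar y-\id$. For adjacent vortices, $|R_x-R_{x'}|$ is bounded by the nearby $|\epsilon|$. Summing \eqref{fjm} over a Whitney decomposition, we get
\begin{equation}\label{strain}
\sum\bar s^2+\sum|\epsilon_x|^2+\sum_X\ell_X^{-20}\|\nabla u_X\|^2\le C_0(\St+\ff),
\end{equation}
where $\|\nabla u_X\|$ is taken over the support of $X$.

\step2{Reduction to an unstrained model}
Let $w$ vanish at frozen vortices. Give each unit cell the value of $w$ at a nearby vortex, or $0$ if there is none. The Sobolev inequality for this function of cells gives
\begin{equation}\label{sobolev}
\|w-\langle w\rangle\|_{\ell^6}\le C\|\nabla w\|,\qquad\text{hence}\qquad|Q_jw(x)-\langle w\rangle|^2\le CL_j^{-1}\|\nabla w\|^2,
\end{equation}
where $\langle w\rangle$ is the average over cells. Let $\PP=\sum_{\text{free}}\PP_{J(x),x}$, and let $A$ be the form $c_M\beta\|\nabla w\|^2$. We have $-\log\int e^{-\HH_F}=\FF[\HH_F(\bar y+\cdot)]$. By the covariance bound, adding $\PP$ raises this by at most
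$$\int_0^1\operatorname{tr}\PP(A+2t\PP)^{-1}dt=\frac12\log\det(1+2A^{-1}\PP)\le C\sum_xL_{J(x)}^{-3}+C\log L=\Err .$$
Here we used \eqref{sobolev} on the subspace $\langle w\rangle=0$, and interlacing. The two remaining eigenvalues are at most $L^C$.

Define the Taylor remainders and the unstrained Hamiltonian
$$\tilde\Phi_X(w)=\Phi_X(\id+w)-\Phi_X(\id)-\Phi_X'(\id)w,\qquad\HH^0(w)=\sum_X\tilde\Phi_X(\bar R_xw)+\PP(w).$$
Let $\nu$ and $\nu^0$ be the centered measures of $\HH_F(\bar y+\cdot)+\PP$ and of $\HH^0$, with Brenier coupling $(w,w^0)$. Displacement convexity of the entropy \cite{Vi} gives
$$\int\nu\log\nu\ge\int\nu^0\log\nu^0-\E\big[(\HH^0)'(w^0)(w-w^0)\big].$$
We add the energies, expanding each $\Phi_X$ from $\id+\bar R_xw^0$ to $\id+u_X+\bar R_xw$. The first-order terms in $w-w^0$ cancel. The remainders of barriers and pins are nonnegative, and those of weak terms are bounded by \eqref{weak}.

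The remainder of an elastic term is $\beta\,\E\,G[\epsilon_x+\xi,\epsilon_x+\xi]$, where $\xi=\bar R_xb_x(w-w^0)$ is centered and $G\ge c_M$ is an average of $f''$. Let $G_0$ be the value of $G$ at $w=w^0=0$. Then $\E|G-G_0|^2\le C/\beta$. Since $\E\,G_0[\epsilon_x,\xi]=0$, this remainder is at least
$$\beta G_0[\epsilon_x,\epsilon_x]-C\sqrt\beta|\epsilon_x|^2+c_M\beta\,\E|\xi|^2 .$$
The last term absorbs the part of the weak remainders involving $w-w^0$. With \eqref{strain}, we obtain
\begin{equation}\label{reduction}
-\log\int e^{-\HH_F}\ge\FF[\HH^0]+\beta\sum_{\text{good}}f(\bar b_x)+\sum_{X\text{ weak}}\Phi_X(\id)+\sum_X\sigma_X\cdot u_X-\Err .
\end{equation}
Here $\sigma_X=\E\,\tilde\Phi_X'(\bar R_xw^0)$, plus $\Phi_X'(\id)$ if $X$ is weak.

Let $\HH^\T$ be the analogue of $\HH^0$ on $\LL/L\LL$, with all terms present, $R\equiv1$ and $J\equiv k$. Let $\sigma_X^\T$ be the corresponding stresses. All the Hamiltonians in Steps 3 and 4 have Hessian at least $c\beta(\|\nabla w\|^2+L^{-2}\|w\|^2)$. By \eqref{sobolev} and Lemma \ref{barrier}, their centered measures satisfy, for $m=0,1,2$,
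\begin{equation}\label{moments}
\|\nabla w(x)\|_{L^p}\le C_p\beta^{-1/2},\qquad\|\PP_{j,x}\|_{L^p}\le C_pL_j^{-3},\qquad\|\tilde\Phi_X^{(m)}\|_{L^p}\le C_p\beta^{m/2}\ell_X^{-50}.
\end{equation}
They also satisfy the probabilistic assumptions of Lemma \ref{local}. If $R_x$ is replaced by $R_xe^{it\theta(x)}$, then \eqref{moments} and \eqref{poincare} give
\begin{equation}\label{rotate}
\|\dot\GG-\E\dot\GG\|_{L^4}\le C\|\theta\|,\qquad\|\ddot\GG\|_{L^2}\le C\|\theta\|^2 .
\end{equation}

\step3{The unstrained free energy}
We claim that $\FF[\HH^0]=\FF[\HH^\T]+\Err$.

For $j_0-1\le j\le k$, define $\HH^0_j$ as $\HH^0$ with $J$ replaced by $\min(j,J)$. Let $\HH^0_{j_0-2}=\beta\sum|w(x)|^2$, whose free energy is $\log(\beta/\pi)$ per free vortex. We join $\HH^0_{j-1}$ to $\HH^0_j$ by interpolating the pins linearly and inserting the new terms as $\tilde\Phi_X(t\bar R_xw)$. The increment of $\FF$ is $\sum_x\int_0^1\E\,O_{j,x}\,dt$, where $O_{j,x}$ is the $t$-derivative of the part rooted at $x$. By \eqref{moments},
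\begin{equation}\label{increment}
\|O_{j,x}\|_{L^2}\le CL_{j-1}^{-3}.
\end{equation}
We do the same for $\HH^\T$, and compare site by site.

Suppose that $d=d(x)\ge d_0$, that $\bar s(x)\le c_0$, and that $L_j\le d/\log^{C_2}d$ for a large absolute $C_2$. Let $p=L_{\max(j,j_0)}\log^{50}d$. In $x+P_p$, the interpolating Hamiltonian agrees with that of the perfect torus equipped with the orientations $R_xe^{i\theta}$, where $\theta$ is set to $0$ outside $P_{2p}$. By Lemma \ref{local} with $\tau=\log^2d$, the two values of $\E\,O_{j,x}$ differ by at most $d^{-10}$. By rotation invariance we may take $R_x=1$.

On the torus we expand in $\theta$. The observable itself does not depend on $\theta$, since $\theta(0)=0$. By \eqref{calculus} and \eqref{rotate}, the first-order term is a linear form of norm at most $CL_{j-1}^{-3}$, and the remainder is at most $CL_{j-1}^{-3}\|\theta\|^2$. The symmetry $w(v)\mapsto-w(-v)$ shows that the linear form only sees the even part of $\theta$. By \eqref{theta}, the expectation differs from its value at $\theta=0$ by at most
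$$CL_{j-1}^{-3}\Big(p^{3/2}\frac{p^2}{d^2}\bar s+p^3\frac{p^2}{d^2}\bar s^2\Big)\le C\Big(\frac p{L_{j-1}}\Big)^3\Big(\frac pd\Big)^{1/2}(\bar s^2+d^{-3}).$$
The sum over the levels considered is at most $C(\bar s^2+d^{-3})$. For $j\le j_0$ this uses $d\ge L_{j_0}^8$, and for $j>j_0$ it uses \eqref{scales} and the choice of $C_2$.

By \eqref{increment}, the other levels contribute at most $d^{-3}\log^Cd$. A site with $d<d_0$ or $\bar s>c_0$ contributes at most $C$ in all. There are $L^3-O(\ff)$ free vortices, so the claim follows.

\step4{The unstrained stress}
We claim that $\sum_X(\sigma_X-\sigma_X^\T)\cdot u_X=\Err$.

The roots with $d<d_0$ are handled by \eqref{moments}. Group the others into Whitney cells $W$, each contained in $x+P_{d/200}$ for some $x\in W$, where $d=d(x)$. Set $\Omega=x+P_{d/100}$ and
$$O=\sum_{X\text{ rooted at }x'\in W}\tilde\Phi_X'(\bar R_{x'}w)\cdot u_X,\qquad B_W^2=\sum_{X\text{ rooted in }W}\ell_X^{-20}\|\nabla u_X\|^2 .$$
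Again we may take $R_x=1$. In $\HH^\T$, replace all the terms and pins which involve $\Omega$ by those of $\HH^0$. The latter have level at most $J(x)+1$. By Lemma \ref{local} with $\tau=\log^2d$, the expectations of $O$ for this hybrid and for $\HH^0$ differ by at most $B_W$.

Join the hybrid to $\HH^\T$ by turning the orientations, interpolating the pins and inserting the missing terms. By \eqref{moments} the last two operations contribute at most $\log^Cd$ to $\|\dot\GG\|_{L^2}$. By \eqref{theta}, $\|\theta\|\le Cd^{3/2}\bar s(x)$. Also \eqref{poincare} and \eqref{moments} give
$$\|O-\E O\|_{L^2}\le C\sqrt\beta B_W,\qquad\E|\dot O|\le C\sqrt\beta B_W\|\theta\|.$$
Hence, by \eqref{calculus} and \eqref{rotate}, $\E O$ varies by at most $C\sqrt\beta B_W(d^{3/2}\bar s(x)+\log^Cd)$. There are at most $CN_r(F)$ cells $W$ of side $r$. The claim follows from Young's inequality and \eqref{strain}.

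\step5{The stress of the perfect crystal is a pressure}
We claim that $\sum_X\sigma_X^\T\cdot u_X=\Err$.

Group the terms into classes according to their kind, their level and, for pair terms, the length $|v|$. The contribution of a class of range $\ell$ at the root $x$ can be written
$$\sum_{x'}\mathsf k(x'-x)\cdot(\bar R_x\bar b_{x'}-\e).$$
The kernel $\mathsf k$, with values in $\C^8$, can be chosen invariant under the point group of $\LL$. By \eqref{weak} and \eqref{moments}, the sum of $\ell^{30}\|\mathsf k\|$ over all classes is at most $C_0\eta\beta$. The class is present at all roots with $d\ge C_0\ell^2$, so the sites near the other roots only contribute $\Err$. Now
$$\bar R_x\bar b_{x'}-\e=\epsilon_{x'}+\operatorname{Im}(\bar R_xR_{x'})\,i\e+O(|\epsilon_{x'}|^2+|R_x-R_{x'}|^2).$$
The last term gives $\Err$, by \eqref{strain}. The middle term cancels between $(x,x')$ and $(x',x)$, because $\mathsf k(v)\cdot i\e$ is even in $v$.

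For the first term, $\sum_v\mathsf k(v)$ is invariant under rotations and reflections, hence is a real multiple of $\e$. Moreover $\operatorname{Re}\alpha(\epsilon_x)=\frac12(D(\bar b_x)-1)+O(|\epsilon_x|^2)$. The sum $\sum_{\text{good}}D(\bar b_x)$ may be computed in the original configuration. There, the triangles with good vertices tile the layers up to an area $O(\ff)$, and all but $O(\ff)$ vortices are good. So $|\sum_{\text{good}}(D(\bar b_x)-1)|\le C_0\ff$, which proves the claim.

\step6{Conclusion}
We have $f(\e)=\lambda$. Integrating the pins of $\HH^\T$ over the constant mode, \eqref{zcirc} gives
$$\FF[\HH^\T]+\sum_{X\text{ weak, on the perfect torus}}\Phi_X(\id)\ge-\log Z_k^\circ-C_0 .$$
The sum differs from the one in \eqref{reduction} by $\Err$. We insert Steps 3--5 in \eqref{reduction}, subtract the constant $\lambda\beta\sum D(\bar b_x)$, and use $f-\lambda D\ge c_Ms^2$ together with $C_0\eta\ll c_M$.
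\end{proof}

\section{The Peierls estimate}\label{secpei}

\begin{proof}[Proof of Proposition \ref{peierls}]
We attach a charge $\NN$ to the surviving defects. We show that all entropies and errors are at most $\NN+o(\NN)$, while the cost is at least $10\NN$.

\step1{Witnesses and charges}
Let $\CC$ be a small cluster of level $j<k$. By Proposition \ref{activity}(2), $1-\pi_\CC$ is at most a sum of terms of three kinds. To each term we attach a vortex, called a \emph{witness} of level $j+1$:
\begin{itemize}
\item the indicator that a shell is bent, the witness being its vortex of coordinates $(0,2r_j)$;
\item the indicator that a vortex of a shell is tight, the witness being this vortex;
\item the number $e^{-T_j/2}$, the witness being a center.
\end{itemize}
We expand the product over clusters. The shells of distinct clusters are disjoint, since a shell of level $j$ lies within $100r_j$ of its cluster and at distance at least $r_j/4$ from $\DD_j$. Among the twisted vortices of level $j$, we also select a maximal $L_j$-separated set, and call its elements witnesses of level $j$.

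We place a charge $n_{j_0}$ in each unit cell of the core, $n_j/j$ at each point of a chain of level $j$, $n_j$ at each twisted witness of level $j$, and $n_{j+1}-n_j$ on each small cluster of level $j<k$. The last one counts as a charge of level $j+1$. Let $\NN$ be the total charge.

We claim that each point of $\DD_j$ has a charge at least $n_j$, of levels at most $j$, within distance $L_j$. This is clear for $j=j_0$ and for the marks of level exactly $j$. Assume it for $j$ and take a point of $\DD_j$. If its component is small, the extra charge $n_{j+1}-n_j$ is nearby. Otherwise its component contains a point at distance in $(2L_j,2L_j+1000r_j]$, and the two points collect $2n_j\ge n_{j+1}$. This proves the claim.

It follows that $N_r(\DD_j)\le C\NN/n_j$ for $r\ge L_j$, and that $\NN\ge n_k$ if $\DD_k\neq\emptyset$. Let $\Sigma$ be the union of the unit cells meeting the core, a chain or a witness. The points of level at most $j$ lie within $L_j$ of $\DD_j$, and there are at most $Cj\NN/n_j$ others. Thus $N_r(\Sigma)\le Cj\NN/n_j$ for $r\ge L_j$, and for all $r$ if $j=j_0$. By \eqref{scales},
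\begin{equation}\label{sparse}
\mathcal E(\Sigma)\le\NN\sum_{j\ge j_0}j^C/n_j=o(\NN).
\end{equation}

\step2{Summation over the marks}
A \emph{record} consists of $n=\lfloor\NN\rfloor$, of $\Sigma$ with its core cells indicated, and of the cell, level and kind of each witness. Describing $\Sigma$ by its dyadic tree, \eqref{sparse} leaves $e^{o(n)}$ choices for it. Weighting each witness by $e^{-\text{charge}}$ shows that there are at most $e^{n}C^{N_1(\Sigma)}$ choices for the rest. So there are at most $e^{n+o(n)}$ records with a given $n$. It suffices to show that each has weight at most $e^{-10n+o(n)}Z_k^\circ$.

Fix a record, and let $\NN'$ be its charge without the chains. By (b), the integral of $\prod\bar q_j$ over the families of chains in $\Sigma$ of charge at least $n-\NN'$ is at most $e^{-10(n-\NN')+N_1(\Sigma)}$.

Next fix the configuration and the witnesses, and sum over the sets of twisted vortices. This leaves at most the product of the $g_{j,x}$ over the vortices farther than $L_j$ from the twisted witnesses of level $j$. It also leaves the constraint $g_{j,x}<1$ at these witnesses.

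Let $F$ be the union of the cells within $10^6$ of a core cell or of the cell of a twisted or tight witness. Until Step 5 we assume that $F\neq\emptyset$.

\step3{Counting the graphs}
Fix the configuration in $F$, including the links inside $F$ and the bad vortices. By the hard core, the integral over these data of
$$\exp\Big(-\frac{\beta\kappa}2\sum_{\text{links with two bad ends}}|x-x'|^2\Big)$$
is at most $C^{N_1(F)}=e^{o(n)}$.

Cover $\T_L\setminus F$ by dyadic cells $W$ whose side $r_W$ is within a factor $4$ of $\max(1,10^{-5}\dist(W,F\cup\Sigma))$. At most $CN_r(\Sigma)$ of them have side $r$. The ball of radius $1000r_W$ around $W$ misses the core. Choose a chart on the ball of half this radius, centered at a vortex nearest to $W$.

List the transition maps to the charts of the cells within $100r_W$, and the coordinates of the frozen vortices and witnesses within $100r_W$. There are at most $(2r_W)^C$ possibilities for each $W$. By \eqref{sparse}, there are $e^{o(n)}$ lists.

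Suppose that two configurations have the same list. Matching vortices with equal coordinates is consistent across charts. It defines an isomorphism of the graphs of bonds which fixes the frozen vortices, matches the witnesses, and moves a vortex of $W$ by at most $20r_W$. So all configurations with a given list arise from any one of them by moving the free vortices, as in Section \ref{secfree}. Their distances to $F$ stay comparable to $d(x)$.

\step4{The cost of one graph}
We use \eqref{split}. We drop the compression terms, and the barriers and pair terms absent from $\HH_F$, all of which are nonnegative. In doing so we retain a factor $e^{-\beta L_j}$ for each tight witness of a cluster of level $j$. By (a), replacing the $U_{j,x}$ by those of $\HH_F$ changes the exponent by at most
$$\sum_je^{-n_j/10}L_j^C\big(N_1(F)+n/n_j\big)=o(n).$$
We are left with the integral in Proposition \ref{free}, restricted to the event $\mathcal A$ that the bent shells are bent and that $g_{j,x}<1$ at the twisted witnesses.

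Let $\Theta(y)^2$ be the sum of the left-hand sides of \eqref{bent} over the bent shells, plus the sum of $\beta\delta_jL_{j-1}^3|\alpha_{j-1}-\alpha_j|^2$ over the twisted witnesses. On $\mathcal A$,
$$\Theta^2\ge\Theta_0^2:=\sum_{\text{bent}}c_1n_j+c_M\beta\sum_{\text{twisted}}L_{j-1},$$
where $j$ is the level of the cluster, respectively of the witness. We have $\Theta(\bar y+w)\le\Theta(\bar y)+|w|_*$, where the seminorm $|w|_*$ is defined like $\Theta$ with $R\e$ replaced by $0$.

The shells are disjoint, the prisms of the twisted witnesses of one level have bounded overlap, and $\sum\delta_j\le1$. Hence \eqref{fjm} and the covariance bound give
$$\Theta(\bar y)^2\le C_0\beta\St,\qquad|w|_*^2\le C_0\beta\|\nabla w\|^2,\qquad\E|w|_*^2\le\sum_{\text{witnesses}}j^C=o(n).$$
By Gaussian concentration, $e^{-c_M\beta\St}\,\mathbb P(\mathcal A)\le e^{-c_M\Theta_0^2+o(n)}$. Since $\mathcal E(F)=o(n)$, Proposition \ref{free} bounds the weight of the graph by $Z_k^\circ e^{o(n)}$ times
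\begin{equation}\label{cost}
\exp\Big(-c_M\beta\mm-c_M\Theta_0^2-\sum_{\text{tight}}\beta L_j-\sum_{\text{third kind}}\frac{T_j}2+C_0\eta\beta\ff\Big).
\end{equation}
The number $\ff$ is at most $C_0$ times the sum of $\mm$ and of the number of twisted and tight witnesses. As $C_0\eta\ll c_M$, the last term is absorbed. We now fix $\gamma$ so that
$$10(\gamma-1)\le c_Mc_1 .$$
Then each bent shell costs at least ten times its charge. For $\beta$ large the same holds for the other witnesses and for the core cells. So \eqref{cost} is at most $e^{-10\NN'}$, as required.

\step5{The case $F=\emptyset$}
There is then no bad vortex. For standard configurations, Steps 3 and 4 apply with $\mu^\circ$ and \eqref{zcirc} in place of Proposition \ref{free}, at the price of a factor $L^C=e^{o(n)}$.

There remain the nonstandard configurations, with or without marks. We add the cell of the origin to $\Sigma$, with a charge $n_k$, and freeze its neighborhood. It is enough to show that $\St\ge c_0L$, since $c_M\beta L\gg n_k+\beta$.

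The lift of the configuration to $\C\times\Z$ has a global chart. The three periods act on its horizontal coordinate by $v\mapsto\omega^{m_i}v+p_i$, with $p_i\in\Lambda$, and they increase $\bar y$ by $L$, $\omega L$ and $0$. By \eqref{fjm} and Poincar\'e's inequality, the mean square distance on $P_{10L}$ from $\bar y$ to some $R\,\id+c$ is at most $C_0\St/L$.

If $\St<c_0L$, it follows that $\omega^{m_i}=1$, and that $Rp_1,Rp_2,Rp_3$ are within $1/4$ of $L,\omega L,0$. Thus $p_2=\omega p_1$ and $p_3=0$. Counting vortices gives $|p_1|^2=L^2$. As $2$ is prime in $\Z[\omega]$ and $L$ is a power of $2$, the number $p_1/L$ is a unit. So the configuration is standard, a contradiction.
\end{proof}

\section{Upper bound for the activities and proof of the main theorem}\label{secact}

\begin{proof}[Proof of Proposition \ref{activity}]
We transplant a filling to a torus, where Proposition \ref{peierls} applies. Write $\ell=L_k$ and $r=r_k$. In this proof $L$ is a power of two in $[L_{k+1},2L_{k+1}]$, and $Z_k,Z_k^\circ$ refer to this auxiliary torus.

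\step1{Pinning the shell}
Given $R$, $c$ and a function $v$ on $\LL/L\LL$, write $y=R(\id+u)+c$ and set
$$G_x(u)=\beta\ell^{-2}|Q_ku(x)-v(x)|^2+\psi\big(|Q_ku(x)|/c_2\ell\big).$$
Where the bonds are bounded, the second differences of $Q_ku$ are $O(1/\ell)$. So if $G$ is finite on $x+P_\ell$, then $|\nabla Q_ku(x)|\le C_0\sqrt{c_2}$ and $|u(x)|\le C_0\ell$. We fix $c_2$ so small that \eqref{redundant} then applies at $x$.

If the shell is not bent then, for a suitable $R$, the restriction of $Q_ku$ to $P_{10r}\setminus P_r$ extends to the torus with $\beta\|\nabla\cdot\|^2\le Cc_1n_k$. Choose $c$ so that the extension has mean zero; it is then $o(\ell)$ by Sobolev's inequality. Let $v$ be its projection on the Fourier modes of frequency at most $1/\ell$. Then
\begin{equation}\label{net}
\beta\|\nabla v\|^2\le Cc_1n_k,\qquad\sum_{P_{9r}\setminus P_{2r}}G_x(u)\le Cc_1n_k .
\end{equation}
There are at most $k^C$ such modes. Rounding $(R,c,v)$ to precision $L^{-C}$ preserves \eqref{net}. Given the positions outside $P_{8r}$, we thus need at most $e^{k^C}$ triples.

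\step2{The pinned torus}
Let $\mu_v$ be the Gibbs measure of $\HH(\id+u)-\lambda\beta L^3+\sum G_x$ on the torus. Let $I'(v)$ be its partition function and $m_v$ its mean. Its Hessian is at least $c\beta(\|\nabla w\|^2+\ell^{-2}\|w\|^2)$, and $v$ enters only through a linear term. The covariance bound and Sobolev's inequality give
$$\|m_v-m_{\tilde v}\|_\infty\le C\ell^{-1}\|v-\tilde v\|.$$
Take first $\tilde v=0$, for which $m_{\tilde v}=0$, and then a unit translate of $v$. By \eqref{net} and \eqref{scales}, $|m_v|\le\ell^{1/2}$ and $|\nabla m_v|\le\ell^{-1/2}$. So Lemma \ref{barrier} applies to all barriers under $\mu_{tv}$, for $t\in[0,1]$.

Substituting $u\mapsto u+tv$, we deduce that the second derivative of $-\log I'(tv)$ is at most $C\beta\|\nabla v\|^2$. Its first derivative vanishes at $0$. Under $\mu^\circ$, with the average of $u$ shifted to within $L^{-C}$ of $0$, we have $\sum G_x\le k^C$ for $v=0$ with probability at least $1/2$. Therefore
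\begin{equation}\label{pinned}
I'(v)\ge e^{-Cc_1n_k-k^C}Z_k^\circ .
\end{equation}

\step3{Exchanging the interiors}
Fix $(R,c,v)$, the part $\iota$ of the filling inside $P_{3r}$, and the positions $o$ outside $P_{8r}$. Let $I$ be the integral, over the positions in $P_{8r}\setminus P_{3r}$, of the factors involving the inside of $P_{8r}$, multiplied by $\exp(-\sum_{P_{9r}\setminus P_{2r}}G_x)$. Let $\mu$ be the corresponding probability measure. By Step 1 the compression terms play no role, so $\mu$ is strongly log-concave.

Assume that at some point of the domain of integration, $\sum G_x\le L$ and the barriers and compression terms rooted in $P_{9r}\setminus P_{2r}$ are at most $2\beta\ell$. This holds if $(\iota,o)$ comes from a filling satisfying \eqref{net}. Integrating over a ball of radius $L^{-C}$ around that point, $I$ is at least $e^{-L^C}$ times the factors which depend only on $\iota$. Consequently the sum of the barriers exceeds $L^C+t$ with $\mu$-probability at most $e^{-t}$.

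Lemma \ref{local} now applies to $\mu$ and $\mu_v$, with $\Omega=P_{7r}\setminus P_{4r}$ and $\tau=k^2$. The laws of $\xi=u|_{P_{6r}\setminus P_{5r}}$ are therefore within $1/2$ in total variation.

No factor reaches across $P_{6r}\setminus P_{5r}$. So these laws have densities $A_{\rm in}A_{\rm out}/I$ and $A'_{\rm in}A'_{\rm out}/I'$. Here $A_{\rm in}(\xi)$ is the integral of the factors not involving the outside of $P_{6r}$, and $A_{\rm out}(\xi)$ is the integral of the others. The square root of the product of the two densities has integral at least $1/2$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{swap}
I\,I'\le4\int A_{\rm in}A'_{\rm out}\,d\xi\ \int A'_{\rm in}A_{\rm out}\,d\xi .
\end{equation}

Since $G_x\ge0$, the last integral is at most the weight $Z_{\rm in}(o)$ of the perfect crystal in $P_{8r}$ with exterior $o$. The other integral describes the filling inserted in the torus. After integration in $\iota$, it is at most $L^C(Z_k-Z_k^\circ)$, where $L^C$ accounts for the choice of a chart.

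We sum over $(R,c,v)$ and use \eqref{net}, \eqref{pinned} and Proposition \ref{peierls}. The fillings of $P_{8r}$ with exterior $o$ have total weight at most
\begin{equation}\label{small}
e^{Cc_1n_k+k^C-n_k}Z_{\rm in}(o)\le e^{-2n_k/3}Z_{\rm in}(o),
\end{equation}
provided $Cc_1\le1/4$. This is our choice of $c_1$.

Under the assumption of (2), inequality \eqref{swap} holds for all $o$ within $L^{-C}$ of the actual positions. The factors depending only on $\iota$ cancel from its two sides. What remains of $I$, $I'$ and $\int A_{\rm in}A'_{\rm out}$ lies between $e^{-L^C}$ and $e^{L^C}$. Hence $Z_{\rm in}(o)\ge e^{-L^C}$. Integrating over these $o$ gives $Z\ge e^{-L^C}\ge e^{-T_k/2}$, which is (2).

\step4{Regularity}
By \eqref{small}, the numerator of \eqref{zeta} equals $\int z\,e^{-\mathcal W}dy|_{P_{20r}}$. Here $z$ is a measure in $\CC$, of mass at most $e^{-2n_k/3}$, which depends only on $y|_{P_{11r}\setminus P_{8r}}$. We set $z=0$ when these positions do not form an embedded shell. This defines $\zeta$ for all $y^\partial$, and derivatives in $y^\partial$ fall only on $e^{-\mathcal W}$.

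Let $\Psi$ be the sum of the barriers and compression terms in $\mathcal W$. Derivatives of $e^{-\mathcal W}$ of order at most two are bounded by $L^C(1+\Psi)^4e^{-\mathcal W}$. Also $\mathcal W\ge\Psi-L^C$, on a domain of volume at most $e^{L^C}$. Distinguishing whether $\Psi\le4T_k$ or not, we find
$$\int(1+\Psi)^4e^{-\mathcal W}\le CT_k^4\big(Z+e^{-T_k}\big).$$
The quotient rule gives $\|\zeta\|_{C^2}\le T_k^Ce^{-2n_k/3}\le e^{-n_k/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By induction, the weights $\rho_k$ exist at all levels and satisfy both propositions. Choose $k\ge j_0$ with $L_{k+1}\le L\le L_{k+2}$. The successive erasures couple the Gibbs measure with $\rho_k/Z_k$.

Conditionally on the result of the erasure of level $j$, the erased clusters form the hard-core gas \eqref{gas}. Their expected number is at most the total activity, hence at most $L^3e^{-n_j/2}$. The expected fraction of vortices that are ever moved is thus at most
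$$C\sum_{j\ge j_0}r_j^3e^{-n_j/2}\le\frac1\beta .$$
By Proposition \ref{peierls} and Section \ref{secconv}, the final configuration is a translate of a sample of $\mu^\circ$, except with probability $e^{-n_k}+e^{-L_k}\le1/\beta$. Distances to a translate of $\Lambda$ are at most $1$, so \eqref{eqmain} follows from \eqref{perfect}. Finally \eqref{bragg} follows from \eqref{eqmain} and $\cos t\ge1-t^2/2$.
\end{proof}

\end{document}
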